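# Exactness of free Burnside groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct almost equivariant random sections of the quotient maps that occur in the geometric construction of periodic groups. They show that free Burnside groups of large odd exponent are exact, and in fact bi-exact, so that their group factors are solid. We also show that these groups have the rapid decay property and satisfy the Baum–Connes conjecture.

## Introduction.

A C\*-algebra is exact when taking spatial tensor products with it preserves short exact sequences. A discrete group $\Gamma$ is exact precisely when $C^*_{\rm red}(\Gamma)$ is [17]. For a group with finite generating set $S$, this is equivalent [16, 21] to Yu's property A: for each $\epsilon>0$ there are a finite set $F\subseteq\Gamma$ and a map $\xi:\Gamma\to\operatorname{Prob}(\Gamma)$ with
$$\operatorname{supp}\xi(g)\subseteq gF,\qquad \|\xi(gs)-\xi(g)\|_1\le\epsilon\qquad(g\in\Gamma,\ s\in S).\tag{1}$$
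An exact group is *bi-exact* if there is also a map $\mu:\Gamma\to\operatorname{Prob}(\Gamma)$ with
$$\lim_{g\to\infty}\|\mu(sgt)-s\mu(g)\|_1=0\qquad(s,t\in\Gamma).\tag{2}$$
Hyperbolic groups are bi-exact. The von Neumann algebra of a bi-exact group is solid, meaning that its diffuse subalgebras have amenable relative commutants. See [22] and [6, Chapters 5 and 15].

Dykema [12] showed that exactness is preserved by amalgamated free products. It can be lost on passing to a quotient, as Gromov's monsters show [14]. The quotient that concerns us is the free Burnside group
$$B(m,n)=\mathbf F_m/\mathbf F_m^{\,n},$$
where $G^n$ denotes the subgroup of $G$ generated by all $n$th powers. This is the free product of $m$ copies of $\mathbf Z/n$ in the variety of groups of exponent $n$. For $m\ge2$ and large odd $n$ it is infinite, by the theorem of Novikov and Adian [1], and even nonamenable [2]. Ozawa lists its exactness as an open problem in [23].

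No general principle about periodic groups or limits of hyperbolic groups can decide this problem. Coulon and Gruber [9] have constructed nonexact finitely generated groups of finite exponent, and Gromov's monsters are limits of hyperbolic groups.

We prove the following. *Let $G$ be a nonelementary torsion-free hyperbolic group. For every sufficiently large odd $n$, the group $\Gamma=G/G^n$*

1. *is exact, and moreover bi-exact* (Theorem 3.3);
2. *has the rapid decay property* (Theorem 4.4);
3. *satisfies the Baum–Connes conjecture without coefficients* (Corollary 4.5).

*In particular, this applies to $B(m,n)$.* Even exponents are not treated here.

The closest earlier results known to us concern infinite presentations satisfying a classical small cancellation condition. For these, Sledd [25] proved finiteness of the asymptotic dimension, Oyakawa [20] proved bi-exactness, and Arzhantseva and Druţu [3] treated rapid decay. Burnside presentations satisfy no such condition, because a relator of one rank can contain long parts of relators of all lower ranks.

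Dykema obtains his completely positive maps by averaging over the place at which a reduced word is cut. We average over the threshold at which one side of a relator is exchanged for the other. Following Delzant and Gromov [11] and Coulon [7], we write $\Gamma$ as the limit of hyperbolic groups $G_0\to G_1\to\cdots$. The averaging gives a random section $G_{j+1}\to G_j$ which commutes with multiplication by a generator, on either side, except with probability $O(2^{-j})$. These errors are summable, so (1) and (2) pass to the limit.

The groups $G_j$ are described in §1. In §2 we construct the lifts from which the sections are made. Exactness is proved in §3, and §4 deals with rapid decay and K-theory.

## §1. The construction of periodic quotients.

**1.1.** We write $(x|y)_z=\frac12\big(d(z,x)+d(z,y)-d(x,y)\big)$. A length space is $\delta$-hyperbolic if
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$$
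for all $x,y,z,w$. We use the following standard consequences. First,
$$(x|y)_a,\ (x|y)_b\le T\quad\Longrightarrow\quad d(a,b)\le|d(x,a)-d(x,b)|+2T+2\delta.\tag{3}$$
Second, a path from $x$ to $y$ of length at most $d(x,y)+\delta$ contains a point within $(x|y)_a+3\delta$ of $a$. If the space is geodesic, then triangles are $4\delta$-slim and quadrilaterals are $8\delta$-slim. In that case the Morse lemma also applies: a quasi-geodesic is at bounded Hausdorff distance from any geodesic with the same endpoints, and the bound depends only on $\delta$ and the quasi-geodesic constants.

**1.2.** We now state the result of Delzant and Gromov [11] in the form given by Coulon [7, §§3–7]; see also the induction step in [8].

Let $G$ be a nonelementary torsion-free hyperbolic group. There are constants $\delta\ge1$, $\rho\ge10^{10}\delta$, $0<\lambda\le10^{-3}$ and $0<\epsilon_0<L$ such that, for every sufficiently large odd $n$, the group $\Gamma=G/G^n$ is the direct limit of a sequence of surjections
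$$G=G_0\to G_1\to G_2\to\cdots$$
with properties (a)–(c) below. The constants are fixed before $n$ is chosen, since the construction uses the size of $n$ only to bound the translation lengths of relators from below.

**(a)** The group $G_j$ acts properly and cocompactly by isometries on a proper geodesic $\delta$-hyperbolic space $X_j$. Each loxodromic element has stable translation length at least $\epsilon_0$, and the maximal elementary subgroup containing it is infinite cyclic.

**(b)** Write $(X,d_X)$ for $X_j$. The kernel $K$ of $G_j\to G_{j+1}$ is generated by the elements $r_u=h_u^n$, $u\in V$. Here $(\langle h_u\rangle)_{u\in V}$ is a conjugation invariant family of maximal infinite cyclic subgroups, and each $h_u$ has stable translation length at most $L$.

The cylinder $Y_u$ of $h_u$ is an $h_u$-invariant set within Hausdorff distance $1000\delta$ of any geodesic joining the two fixed points of $h_u$ at infinity. Rescale $X$ by $\lambda$, and let $d_{Y_u}\ge\lambda d_X$ be the resulting path metric on $Y_u$. Attach along each $Y_u$ the cone $Y_u\times[0,\rho]$, whose apex $Y_u\times\{0\}$ we call $u$, with metric
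$$\cosh d\big((y,r),(y',r')\big)=\cosh r\cosh r'-\sinh r\sinh r'\cos\min\Big\{\pi,\frac{d_{Y_u}(y,y')}{\sinh\rho}\Big\}.$$
Let $(Z,d)$ be the resulting length space, on which $G_j$ acts isometrically. The distance in $Z$ between two points of $X$ is the infimum of the lengths of chains of points of $X$, each step being measured either by $\lambda d_X$ or in a cone. Distinct apices are at least $2\rho$ apart, and $Z\setminus X$ is the disjoint union of the open balls $B(u,\rho)$.

**(c)** The space $Z$ is $\delta$-hyperbolic, and $X_{j+1}$ is $\bar Z=Z/K$ with the quotient metric. The stabilizer of $u$ in $K$ is $\langle r_u\rangle$. Every $k\in K\setminus\{1\}$ satisfies
$$d(p,kp)\ge\min\{2d(p,V),\rho/5\}\qquad(p\in Z).$$

**1.3.** When working with a single step we use the notation $X,Z,K,V$, and a bar denotes the image in $\bar Z$ or in $G_{j+1}$. Distances and Gromov products refer to $Z$ or $\bar Z$ unless $d_X$ is written. Note that $d\le\frac12d_X$ on $X$.

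By (a), no $h_u$ is conjugate to its inverse. We may therefore choose the generators so that $r_{gu}=gr_ug^{-1}$ for all $g\in G_j$. From (c) and the separation of the apices we get:
$$k\in K\setminus\{1\},\ d(p,kp)\le10^5\delta\quad\Longrightarrow\quad k\in\langle r_u\rangle\text{ for some }u\text{ with }d(p,u)\le\tfrac12d(p,kp).\tag{4}$$
In particular,
$$d(x,kx)>10^5\delta\qquad(x\in X,\ k\in K\setminus\{1\}).\tag{5}$$
From (3) we get the following, both in $Z$ and in $\bar Z$. If $u\ne u'$ are apices, then
$$(x|y)_u,\ (x|y)_{u'}\le10^5\delta\quad\Longrightarrow\quad|d(x,u)-d(x,u')|\ge\rho.\tag{6}$$

The *excess* of a pair of points of $Z$ is
$$e(x,y)=d(x,y)-d(\bar x,\bar y)\ge0.$$
Let $Z^\circ$ be the set of points at distance at least $20\delta$ from $V$. Put $\eta=1/100$ and $\tau=\pi\sinh\rho$. For the rest of the paper, $n$ is odd, is large enough for 1.2, and satisfies $n\lambda\epsilon_0\ge10^4\tau$.

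The next lemma measures angles at an apex, in units of one full relator.

**Lemma 1.4.** *There is a $G_j$-invariant function $(u,x,y)\mapsto\theta_u(x,y)\in\mathbf R$ on $V\times Z^\circ\times Z^\circ$ such that*

(i) $|\theta_u(x,y)+\theta_u(y,z)-\theta_u(x,z)|\le\eta$;

(ii) $|\theta_u(x,r_u^mx)-m|\le\eta$ *for all $m\in\mathbf Z$;*

(iii) *if $(x|y)_u>0$, then* $|\theta_u(x,y)|\le\eta$;

(iv) *for $x,y\in X$, and a constant $C_0$ independent of $j$,*
$$d_X(x,y)\le C_0\big(1+d(x,y)\big)\big(1+\sup\nolimits_u|\theta_u(x,y)|\big).$$

*Proof.* Let $\ell_u$ be the stable translation length of $r_u$ for $\lambda d_X$, so that $10^4\tau\le\ell_u\le n\lambda L$. Given $y,y'\in Y_u$, project them to a geodesic joining the fixed points of $r_u$, oriented by $r_u$, and take the signed $\lambda d_X$-distance between the projections. Let $b_u(y,y')$ be the supremum over all choices. This function is $G_j$-invariant. Up to additive errors of at most $100\delta\le\tau$, it is additive, its absolute value is $\lambda d_X$, and $b_u(y,r_u^my)=m\ell_u$.

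Call $y\in Y_u$ a *foot* of $x\in Z^\circ$ if the point $z=(y,20\delta)$ of the cone satisfies $(z|x)_u\ge10\delta$. An almost shortest path from $u$ to $x$ provides a foot, and even one with $(z|x)_u\ge19\delta$.

On the closed ball of radius $20\delta$ about $u$, the metric $d$ is the cone metric. Hence two points $(y,20\delta)$ and $(y',20\delta)$ at distance less than $40\delta$ satisfy $d_{Y_u}(y,y')<\tau$. By hyperbolicity, this applies to any two feet of the same point.

We claim that if $(x|x')_u>0$, then $x$ and $x'$ have feet less than $\tau$ apart. Join $x$ to $x'$ by a path whose length is less than both $d(x,x')+\delta$ and $d(x,u)+d(u,x')$. If the path avoids the open ball $B(u,20\delta)$, then $(x|x')_u\ge17\delta$ by 1.1, and the two points have a common foot. Otherwise, let $z,z'$ be its first and last points on the sphere of radius $20\delta$. By 1.1, applied to the initial and final subpaths, these determine feet of $x$ and $x'$. Moreover $d(z,z')<40\delta$, since otherwise the path would have length at least $d(x,u)+d(u,x')$. This proves the claim.

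Define $\theta_u(x,x')$ as the supremum of $b_u(y,y')/\ell_u$ over feet $y$ of $x$ and $y'$ of $x'$. Changing the feet changes $b_u$ by at most $6\tau$. So (i)–(iii) hold with errors at most $100\tau/\ell_u\le\eta$.

For (iv), take a chain from $x$ to $y$ as in 1.2(b), of length at most $d(x,y)+1$. It suffices to bound the $d_X$-length of each step by a constant times $1+\sup_u|\theta_u(x,y)|$ times its length in the chain. This is clear for steps measured by $\lambda d_X$. For cone steps with $d_{Y_u}\le\tau$ it follows from the cone formula.

Any remaining step joins points $a,b\in Y_u$ through $u$ and has length $2\rho$. Since the chain is almost shortest, both $(x|a)_u$ and $(b|y)_u$ are at least $\rho-1$. Thus $|\theta_u(a,b)|\le|\theta_u(x,y)|+4\eta$. Each point of $Y_u$ is a foot of itself, so
$$\lambda d_X(a,b)\le\ell_u\big(1+|\theta_u(x,y)|\big).$$
Since $\ell_u\le n\lambda L$, this is the required bound. ∎

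## §2. Preliminary lemmas and a construction.

The first lemma says that two almost shortest lifts can separate before their images do only by turning differently around an apex. It is a variant of the Greendlinger lemma for rotating families [10].

**Lemma 2.1.** *Let $\delta\le\Delta\le2000\delta$, $x\in Z$ and $y,y'\in Z^\circ$. Suppose that*
$$e(x,y)\le\Delta,\qquad e(x,y')\le\Delta,\qquad(\bar y|\bar y')_{\bar x}\ge(y|y')_x+6\Delta.$$
*Then there are an apex $u$ and an integer $m\ne0$ such that*
$$|\theta_u(y,y')-m|\le3\eta,\qquad (x|y)_u,\ (x|y')_u\le23\Delta,\qquad d(x,u)\le(y|y')_x+19\Delta.$$

*Proof.* Put $t=(y|y')_x+6\Delta$. The hypothesis gives $t\le d(x,y)$, so there is a point $p$ with
$$d(x,p)=t,\qquad d(p,y)\le d(x,y)-t+\Delta.$$
Choose $p'$ in the same way for $y'$. Both $(p|y)_x$ and $(p'|y')_x$ are at least $t-\Delta/2$. Hence $(p|p')_x\ge(y|y')_x-2\delta$, and $d(p,p')\le16\Delta$.

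In the quotient,
$$(\bar p|\bar y)_{\bar x}\ge d(\bar x,\bar y)-d(\bar p,\bar y)\ge t-2\Delta,$$
and likewise for $p'$ and $y'$. Hyperbolicity of $\bar Z$ gives $(\bar p|\bar p')_{\bar x}\ge t-4\Delta$, so $d(\bar p,\bar p')\le8\Delta$. Choose $k\in K$ with $d(kp,p')\le9\Delta$. Then
$$d(ky,y')\le d(x,y)+d(x,y')-2t+11\Delta=d(y,y')-\Delta.\tag{7}$$
In particular $k\ne1$.

As $d(p,kp)\le25\Delta$, (4) gives $k=r_u^m$ with $d(p,u)\le13\Delta$. It follows that $d(p',u)\le22\Delta$. These two bounds give the assertions about the position of $u$.

Finally, $k$ fixes $u$, so (7) implies $(ky|y')_u>0$. Apply Lemma 1.4(i)–(iii) to the points $y,ky,y'$. ∎

**Lemma 2.2.** *Let $y,y'\in Z^\circ$.*

(i) *Suppose $u\in V$, $e(u,y)\le\delta$, $e(u,y')\le\delta$ and $(\bar y|\bar y')_{\bar u}\ge6\delta$. Then $\theta_u(y,y')$ is within $3\eta$ of an integer.*

(ii) *Let $\delta\le\Delta\le2000\delta$. Suppose that $e(x,y)$, $e(x,y')$ and $d(\bar y,\bar y')$ are at most $\Delta$, and that $d(y,y')\ge15\Delta$. Then some apex $u$ satisfies*
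$$(x|y)_u,\ (x|y')_u\le23\Delta,\qquad|\theta_u(y,y')|\ge1-3\eta.$$

*Proof.* (i) If $(y|y')_u>0$, use Lemma 1.4(iii). Otherwise apply Lemma 2.1 with $x=u$ and $\Delta=\delta$. The apex it produces is within $19\delta$ of $u$, so it equals $u$.

(ii) We have $(\bar y|\bar y')_{\bar x}\ge(y|y')_x+\frac12\big(d(y,y')-3\Delta\big)$, so Lemma 2.1 applies. ∎

We shall have to decide on which side to pass each apex. The decision must vary slowly with the endpoints, and very slowly when they are far from the apex. For this we use Floyd's conformal metric [13]. For an apex $v$ of $\bar Z$, put
$$\omega_v(z)=2^{-d(v,z)/2\delta},\qquad d_v(a,b)=\inf_\gamma\int_\gamma\omega_v,$$
where $\gamma$ runs over the paths from $a$ to $b$ in $\bar Z$. Clearly
$$d_v(a,b)\le2\,\omega_v(a)\,d(a,b)\qquad\text{if }d(a,b)\le\delta.\tag{8}$$

**Lemma 2.3.** *If $a,b\in\bar Z$ are at distance at least $20\delta$ from $v$ and $(a|b)_v<6\delta$, then $d_v(a,b)\ge\delta/50$.*

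*Proof.* This is Frink's chain argument. Put $q(z,z')=2^{-(z|z')_v/2\delta}$. Hyperbolicity gives
$$q(z_0,z_3)\le2\max\{q(z_0,z_1),q(z_1,z_2),q(z_2,z_3)\}.$$
By induction, every chain $z_0,\dots,z_N$ satisfies $q(z_0,z_N)\le2\sum_iq(z_{i-1},z_i)$. Indeed, choose a link such that the links before it and the links after it each contribute at most half of the sum, and apply the displayed inequality.

A path from $a$ to $b$ has length at least $\delta$. Divide it into arcs with lengths in $[\delta/2,\delta]$. On an arc with endpoints $z,z'$ we have $\omega_v\ge q(z,z')/\sqrt2$. The integral over the path is therefore at least $\delta\,q(a,b)/(4\sqrt2)$, and $q(a,b)\ge1/8$. ∎

**Definition 2.4.** Let $v$ be an apex of $\bar Z$, and let $\bar x,\bar y$ lie in the image of $Z^\circ$. Let $\Theta_v(\bar x,\bar y)$ be the set of numbers $\theta_u(x,y)+m$, where $m\in\mathbf Z$ and $u,x,y$ are lifts of $v,\bar x,\bar y$ with $e(u,x)\le\delta$ and $e(u,y)\le\delta$. Put
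$$A_v=\{(\bar x,\bar y):\Theta_v(\bar x,\bar y)\text{ meets }[0.1,0.4]\},\qquad B_v=\{(\bar x,\bar y):\Theta_v(\bar x,\bar y)\text{ meets }[0.6,0.9]\}.$$

Suppose that $(\bar x|\bar x')_v$ and $(\bar y|\bar y')_v$ are both at least $6\delta$. By Lemmas 1.4(i) and 2.2(i), any element of $\Theta_v(\bar x,\bar y)$ and any element of $\Theta_v(\bar x',\bar y')$ then agree modulo $\mathbf Z$ to within $8\eta$. This is impossible when one pair lies in $A_v$ and the other in $B_v$. By Lemma 2.3, the function
$$p_v(\bar x,\bar y)=\min\Big\{1,\ \frac{50}{\delta}\inf_{(\bar x',\bar y')\in B_v}\big(d_v(\bar x,\bar x')+d_v(\bar y,\bar y')\big)\Big\}$$
therefore equals $1$ on $A_v$ and $0$ on $B_v$.

For $0<t<1$, define the *window*
$$J_v^t(\bar x,\bar y)=\begin{cases}(-0.1,\ 0.6)&\text{if }t<p_v(\bar x,\bar y),\\(-0.6,\ 0.1)&\text{if }t\ge p_v(\bar x,\bar y).\end{cases}$$
In the first case the pair is not in $B_v$, and in the second it is not in $A_v$. In both cases,
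$$\Theta_v(\bar x,\bar y)\subseteq J_v^t(\bar x,\bar y)+\mathbf Z.\tag{9}$$
The integer translates of a window are separated by gaps of length $0.3$.

A pair $(x,y)$ of points of $Z^\circ$ is *$t$-reduced* if $e(x,y)\le\delta$ and $\theta_u(x,y)\in J^t_{\bar u}(\bar x,\bar y)$ for every $u\in V$. This notion is $G_j$-invariant.

**Lemma 2.5.** *For all $x,y\in Z^\circ$ and $0<t<1$, there is $k\in K$ such that $(x,ky)$ is $t$-reduced.*

*Proof.* We may assume $e(x,y)\le\delta$. Write $J_u=J^t_{\bar u}(\bar x,\bar y)$, and call $u$ *bad* for $(x,y)$ if $\theta_u(x,y)\notin J_u$.

A bad apex satisfies $(x|y)_u=0$, by Lemma 1.4(iii). Hence there are only finitely many, by (6). It also satisfies $e(u,x)+e(u,y)\le e(x,y)\le\delta$, so $\theta_u(x,y)\in J_u+\mathbf Z$ by (9).

Let $u$ be the bad apex nearest to $x$. Choose $m$ with $\theta_u(x,y)-m\in J_u$, and put $y'=r_u^{-m}y$. Then
$$d(x,y)-\delta\le d(x,y')\le d(x,u)+d(u,y)=d(x,y).$$
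So $e(x,y')\le\delta$ and $(x|y')_u\le\delta$. The number $\theta_u(x,y')$ is within $2\eta$ of $J_u$, and it lies in $J_u+\mathbf Z$ by (9). Hence it lies in $J_u$.

Suppose $u'$ is bad for $(x,y')$. Then $u'\ne u$, so $|d(x,u')-d(x,u)|\ge\rho$ by (6). Assume that $d(x,u')\le d(x,u)-\rho$. Then $d(u',y)$ and $d(u',y')$ are both at least $d(u,y)+\rho-\delta$, while $d(y,y')\le2d(u,y)$. Thus $(y|y')_{u'}>0$, and $\theta_{u'}(x,y')$ is within $2\eta$ of $\theta_{u'}(x,y)$. The latter number lies in $J_{u'}$, by the choice of $u$. The former lies in $J_{u'}+\mathbf Z$, because $u'$ is bad for $(x,y')$. So it lies in $J_{u'}$, a contradiction.

Replacing $y$ by $y'$ therefore increases the distance from $x$ to the nearest bad apex by at least $\rho$. A bad apex is always within $d(\bar x,\bar y)+\delta$ of $x$, so after finitely many replacements none remains. ∎

**Lemma 2.6.** *Let $\bar x,\bar y,\bar y'$ lie in the image of $Z^\circ$, with $d(\bar y,\bar y')\le\delta$. For all $t$ outside a set of measure at most $200\,d(\bar y,\bar y')$, any $t$-reduced lifts $(x,y)$ and $(x,y')$ satisfy $d(y,y')<15\delta$. If $\bar y=\bar y'$, this holds for every $t$. The same is true for pairs $(y,x)$ and $(y',x)$.*

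*Proof.* Let $\mathcal V$ be the set of apices $v$ of $\bar Z$ with $(\bar x|\bar y)_v\le25\delta$. Their distances from $\bar y$ are $\rho$-separated, by (6). So $\mathcal V$ is finite and $\sum_{v\in\mathcal V}\omega_v(\bar y)\le2$.

By (8), the set of $t$ for which $J_v^t(\bar x,\bar y)\ne J_v^t(\bar x,\bar y')$ for some $v\in\mathcal V$ has measure at most
$$\sum_{v\in\mathcal V}|p_v(\bar x,\bar y)-p_v(\bar x,\bar y')|\le\frac{100}{\delta}\,d(\bar y,\bar y')\sum_{v\in\mathcal V}\omega_v(\bar y)\le200\,d(\bar y,\bar y').$$
This set is empty if $\bar y=\bar y'$.

Take $t$ outside it, and suppose $d(y,y')\ge15\delta$. Lemma 2.2(ii), with $\Delta=\delta$, gives an apex $u$ with $(x|y)_u\le23\delta$ and $|\theta_u(y,y')|\ge0.97$. Since $e(x,y)\le\delta$, we have $\bar u\in\mathcal V$. Thus $\theta_u(x,y)$ and $\theta_u(x,y')$ lie in the same window, which has length $0.7$. This gives $|\theta_u(y,y')|\le0.71$, a contradiction.

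The proof for the other order is identical. ∎

## §3. Exactness of periodic quotients.

Fix $o\in X_0$, and write $o$ also for its image in each $X_j$. For $g\in G_j$ put $|g|_j=d_{X_j}(o,go)$. We use the same letter for an element of $G_0$ and for its images. Then $|s|_j\le2^{-j}|s|_0$. Let $\pi_j:G_j\to\Gamma$ be the quotient map.

**Lemma 3.1.** *There are sections $\sigma_t:G_{j+1}\to G_j$, for $0<t<1$, with the following properties.*

(i) *For each $g$, the map $t\mapsto\sigma_t(g)$ is piecewise constant.*

(ii) *If $s\in G_j$ and $|s|_j\le1$, then $\sigma_t(\bar s)=s$.*

(iii) *For such $s$ and every $g\in G_{j+1}$, each of the equalities*
$$\sigma_t(g\bar s)=\sigma_t(g)s,\qquad\sigma_t(\bar sg)=s\sigma_t(g)$$
*holds outside a set of $t$ of measure at most $100|s|_j$.*

*Proof.* Let $\sigma_t(g)$ be a lift $h$ of $g$ such that $(o,ho)$ is $t$-reduced. It exists by Lemma 2.5, and it is unique by Lemma 2.6 and (5).

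Every window contains $[-\eta,\eta]$. So only the windows at the finitely many apices $v$ with $(\bar o|g\bar o)_v\le\delta$ affect $\sigma_t(g)$. This proves (i).

For (ii), the points $\sigma_t(\bar s)o$ and $so$ are both within $1+\delta$ of $o$. Now apply (5).

For (iii), note that $d(o,so)\le\frac12|s|_j$. Outside the exceptional set of Lemma 2.6, we have $d(\sigma_t(g\bar s)o,\sigma_t(g)o)<15\delta$. Hence $d(\sigma_t(g\bar s)o,\sigma_t(g)so)<16\delta$, and (5) gives the first equality.

For the second, put $k=\sigma_t(g)\sigma_t(\bar sg)^{-1}s\in K$. Translating the pair $(o,\sigma_t(\bar sg)o)$ by $ks^{-1}$ shows that $(ks^{-1}o,\sigma_t(g)o)$ is $t$-reduced. Compare it with $(o,\sigma_t(g)o)$, using the last sentence of Lemma 2.6. Outside the exceptional set we obtain $d(ks^{-1}o,s^{-1}o)<16\delta$, so $k=1$. ∎

**Lemma 3.2.** *There are maps $\nu_j:\Gamma\to\operatorname{Prob}(G_j)$ such that $\nu_j(g)$ is supported in $\pi_j^{-1}(g)$ and, for all $g\in\Gamma$ and $s\in G_0$,*
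$$\|\nu_j(gs)-\nu_j(g)s\|_1\le400\cdot2^{-j}|s|_0,\qquad\|\nu_j(sg)-s\nu_j(g)\|_1\le400\cdot2^{-j}|s|_0.$$

*Proof.* Let $\kappa_i:\ell^1(G_{i+1})\to\ell^1(G_i)$ be the contraction that sends the point mass at $g$ to the law of $\sigma_t(g)$, with $t$ uniform in $(0,1)$. By Lemma 3.1(iii), it commutes with left or right translation by $s$ up to an error of norm at most $200\cdot2^{-i}|s|_0$. (If $|s|_i>1$, this bound is trivial.)

Given $g\in\Gamma$, choose a lift in $G_0$, and let $g_J$ be its image in $G_J$. Apply $\kappa_j\kappa_{j+1}\cdots\kappa_{J-1}$ to the point mass at $g_J$. Since $|g_J|_J\to0$, Lemma 3.1(ii) shows that the result is eventually independent of $J$. Call it $\nu_j(g)$. It does not depend on the chosen lift, because any two lifts agree in $G_J$ for large $J$.

Summing the errors over $i\ge j$ gives the estimates. ∎

**Theorem 3.3.** *Let $G$ be a nonelementary torsion-free hyperbolic group. For every sufficiently large odd $n$, the group $\Gamma=G/G^n$ is exact and bi-exact.*

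*Proof.* Let $S$ be a finite symmetric generating set of $G_0$, and let $\epsilon>0$. Choose $j$ so large that the errors in Lemma 3.2 are at most $\epsilon$ for all $s\in S$.

The group $G_j$ is hyperbolic. Take $\xi_j$ and $F$ satisfying (1) for $G_j$, and $\mu_j$ satisfying (2) for $G_j$. Define
$$\xi(g)=(\pi_j)_*\sum_{h\in G_j}\nu_j(g)(h)\,\xi_j(h),\qquad\mu^\epsilon(g)=(\pi_j)_*\sum_{h\in G_j}\nu_j(g)(h)\,\mu_j(h).$$
Then $\xi(g)$ is supported in $g\pi_j(F)$, and $\|\xi(gs)-\xi(g)\|_1\le2\epsilon$ for $s\in S$. Hence $\Gamma$ is exact.

Let $|g|$ denote word length with respect to $S$. Every lift of $g$ has word length at least $|g|$. So, for $s\in S$ and $|g|$ sufficiently large,
$$\|\mu^\epsilon(sg)-s\mu^\epsilon(g)\|_1\le2\epsilon,\qquad\|\mu^\epsilon(gs)-\mu^\epsilon(g)\|_1\le2\epsilon.$$
Choose $R_k$ so that these inequalities hold for $\epsilon=1/k$ and $|g|\ge R_k$, and so that $R_{k+1}\ge R_k+k$. On the annulus $R_{k+1}\le|g|\le R_{k+2}$, let $\mu(g)$ interpolate linearly in $|g|$ from $\mu^{1/k}(g)$ to $\mu^{1/(k+1)}(g)$. Define $\mu$ arbitrarily on the remaining finite set.

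Multiplication by a generator changes the interpolation weights by $O(1/k)$. Thus (2) holds for multiplication by a generator on either side, and hence in general. ∎

The groups $B(m,n)$ are nonamenable [2]. Their nontrivial elements have finite centralizers [1], so their nontrivial conjugacy classes are infinite. Together with [22] and [26], the theorem gives the following.

**Corollary 3.4.** *Let $m\ge2$, and let $n$ be odd and sufficiently large. Then $C^*_{\rm red}(B(m,n))$ is exact, and $B(m,n)$ embeds coarsely in Hilbert space. The group von Neumann algebra of $B(m,n)$ is a nonamenable solid, and hence prime, $\mathrm{II}_1$ factor.*

## §4. Rapid decay and K-theory.

A finitely generated group $\Gamma$ has the *rapid decay property* if there are constants $C,\alpha$ such that
$$\|f\|_{C^*_{\rm red}(\Gamma)}\le Cr^\alpha\|f\|_2$$
whenever $f$ is supported in the ball of radius $r\ge1$.

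We prove it by the method of centroids, described by Sapir in [24]. We show that the number of possible centres for a triangle with one given side grows by at most a constant factor at each step $G_j\to G_{j+1}$. A ball of radius $r$ involves only $O(\log r)$ steps, so the resulting bound is polynomial. The inductive statement is modelled on Bowditch's finiteness theorem for tight geodesics [5].

In this section, *uniform* means independent of $j$ and of the points considered. Uniform constants may depend on $n$.

Call a pair $(x,y)$ of points of $X$ *taut* if $e(x,y)\le100\delta$ and $|\theta_u(x,y)|\le2$ for all $u$. Put
$$W(x,y)=\{a\in X:(x|y)_a\le300\delta\},$$
and let $\bar X\subseteq\bar Z$ be the image of $X$.

**Lemma 4.1.** *Any three points of $\bar X$ have lifts that are pairwise taut. Moreover, every taut pair $(x,y)$ has the following properties.*

(i) *If $a,b\in W(x,y)$, then $e(a,b)\le2000\delta$ and $|\theta_u(a,b)|\le5$ for all $u$.*

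(ii) *Every point of $\bar X$ within $20\delta$ of a geodesic $[\bar x,\bar y]$ has a lift in $W(x,y)$.*

(iii) *Every $d_X$-geodesic from $x$ to $y$ projects to a uniform quasi-geodesic in $\bar Z$. It passes within a uniform $d_X$-distance of each point of $W(x,y)$.*

*Proof.* Given $\bar x_1,\bar x_2,\bar x_3$, choose $\bar c$ within $4\delta$ of all three sides of a geodesic triangle with these vertices. If $\bar c$ is less than $20\delta$ from an apex, move it a distance $41\delta$ towards $\bar x_1$. Now $\bar c$ has a lift $c\in Z^\circ$, and $(\bar x_i|\bar x_k)_{\bar c}\le45\delta$ for $i\ne k$. By Lemma 2.5 there are lifts $x_i$ such that each $(c,x_i)$ is $\frac12$-reduced. Then $e(x_i,x_k)\le92\delta$ and $|\theta_u(x_i,x_k)|\le1.2+\eta$, so these lifts are pairwise taut.

(i) Let $a,b\in W(x,y)$. Then $e(x,a)+e(a,y)\le700\delta$, and likewise for $b$. By (3),
$$d(a,b)\le|d(x,a)-d(x,b)|+602\delta\le d(\bar a,\bar b)+1302\delta.$$
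The products $(x|a)_u$ and $(a|y)_u$ cannot both vanish, since that would give $(x|y)_a\ge d(u,a)\ge\rho$. Lemma 1.4 therefore gives $|\theta_u(x,a)|\le2+2\eta$. The same holds for $b$, and (i) follows.

For the remaining parts, fix a path $\gamma$ in $Z$ from $x$ to $y$ of length at most $d(x,y)+\delta$. Its length exceeds $d(\bar x,\bar y)$ by at most $101\delta$. Hence the endpoints of any subarc of length $l$ have images at least $l-101\delta$ apart.

(ii) Let $\bar a$ be the given point. Choose $p\in\gamma$ with $d(x,p)=\min\{d(\bar x,\bar a),d(x,y)\}$. Then $(\bar x|\bar y)_{\bar p}\le51\delta$ and $|d(\bar x,\bar p)-d(\bar x,\bar a)|\le141\delta$. By (3), $d(\bar p,\bar a)\le245\delta$. A lift of $\bar a$ within $246\delta$ of $p$ belongs to $W(x,y)$.

(iii) Every subarc of $\gamma$ of length $3\rho$ meets $X$. Choose points $x=w_0,\dots,w_N=y$ of $\gamma\cap X$, in order, whose gaps along $\gamma$ are at most $4\rho$ and, except possibly for the last, at least $\rho$.

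These points lie in $W(x,y)$. By (i) and Lemma 1.4(iv), the distances $d_X(w_i,w_{i+1})$ are uniformly bounded. On the other hand,
$$d_X(w_i,w_k)\ge d(\bar w_i,\bar w_k)\ge\rho(|i-k|-1)-101\delta.$$
So the sequence is a uniform quasi-geodesic both in $(X,d_X)$ and in $\bar Z$. By the Morse lemma in $X$, every $d_X$-geodesic from $x$ to $y$ is at uniform Hausdorff distance from it. This proves the first assertion.

By 1.1, each point of $W(x,y)$ is uniformly close in $Z$ to some $w_i$. By (i) and Lemma 1.4(iv), it is also uniformly close for $d_X$. This proves the second assertion. ∎

**Lemma 4.2.** *Let $a\in X$ and $\bar b\in\bar X$. The number of lifts $b$ of $\bar b$ with $e(a,b)\le2000\delta$ and $\sup_u|\theta_u(a,b)|\le5$ is at most $22^{\,d(\bar a,\bar b)+10^6\delta}$.*

*Proof.* Let $b$ be such a lift. For each integer $i\ge0$, there is by (6) at most one apex $u$ with $(a|b)_u\le10^5\delta$ and $\lfloor d(a,u)\rfloor=i$. Record $\lfloor2\theta_u(a,b)\rfloor$ in position $i$ if there is such an apex, and a blank otherwise. There are $22$ possible symbols, and all positions beyond $d(\bar a,\bar b)+2\cdot10^5\delta$ are blank.

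Let $b'\ne b$ be another such lift. By (5), Lemma 2.2(ii) applies with $\Delta=2000\delta$. It gives an apex that is used in both records, with
$$|\theta_u(a,b)-\theta_u(a,b')|\ge1-4\eta.$$
So the two records differ. ∎

**Lemma 4.3.** *There are a constant $M$ and sets $I_j(g,h)\subseteq G_j$, for $g,h\in G_j$, such that*

(i) $I_j(kg,kh)=kI_j(g,h)$ *for all $k\in G_j$;*

(ii) $I_j(g,h)\cap I_j(h,k)\cap I_j(g,k)\ne\emptyset$ *for all $g,h,k$;*

(iii) $|I_j(1,g)|\le M^{j+1}$ *whenever $|g|_j\le1$.*

*Proof.* Fix a large number $R$. Let $I_0(g,h)$ consist of those $w$ for which $wo$ is within $R$ of every geodesic from $go$ to $ho$. By cocompactness, (ii) holds for $j=0$ if $R$ is large enough.

Define $I_{j+1}(\bar g,\bar h)$ to be the union of the images of the sets $I_j(g,h)$, over all lifts $g,h$ such that $(go,ho)$ is taut. Then (i) is clear, and (ii) follows by induction from Lemma 4.1.

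We take $R/2$ larger than the Morse constant of the quasi-geodesics in Lemma 4.1(iii). The map $X_j\to X_{j+1}$ is $\frac12$-Lipschitz, so induction gives
$$w\in I_j(g,h)\quad\Longrightarrow\quad wo\text{ is within }R\text{ of every geodesic }[go,ho]\text{ in }X_j.\tag{10}$$

We prove a stronger form of (iii). Fix a number $D$, to be chosen below. A *configuration* in $X_j$ is a geodesic segment $[a,b]$ together with a point $m$ on it, at distance at most $D$ from both ends. An end is *pinned* if its distance from $m$ is less than $D$. A pair $(g,h)$ *follows* the configuration if

- some geodesic $[go,ho]$ passes within $10\delta$ of both $a$ and $b$;
- $go=a$ if $a$ is pinned, and $ho=b$ if $b$ is pinned.

The configuration *counts* $w\in G_j$ if $wo$ is within $R+9\delta$ of $m$ and $w\in I_j(g,h)$ for some pair that follows it. Let $N_j$ be the supremum, over all configurations in $X_j$, of the number of elements counted.

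By properness and cocompactness, $N_0$ is finite. Taking $a=m=o$ and $b=go$, and using (10), we get $|I_j(1,g)|\le N_j$ when $|g|_j\le1$. It remains to prove that $N_{j+1}\le MN_j$ for a uniform $M$.

*A bounded family of configurations in $X_j$.* Fix a configuration $(a,m,b)$ in $X_{j+1}=\bar Z$ that some pair follows. If $a$ is pinned, then $a\in\bar X$, and we put $a'=a$. Otherwise choose $a'\in[a,m]\cap\bar X$ within $3\rho$ of $a$. Define $b'$ in the same way.

Fix a lift $\tilde a$ of $a'$. For each lift $\tilde b$ of $b'$ satisfying the conditions of Lemma 4.2, choose a $d_X$-geodesic $[\tilde a,\tilde b]$. For each point $\tilde m$ on it at integer distance from $\tilde a$, take the subsegment consisting of the points within $D$ of $\tilde m$. This gives a family of configurations in $X_j$. By Lemmas 4.2 and 1.4(iv), its size is bounded in terms of $D$, independently of $j$.

It suffices to show that every element counted by $(a,m,b)$ has a lift counted by a member of this family.

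*Lifting a counted element.* Such an element is the image of some $w\in I_j(g,h)$, where $(go,ho)$ is taut and $(\bar g,\bar h)$ follows $(a,m,b)$. The points $a',b'$ are within $18\delta$ of a geodesic $[\bar go,\bar ho]$. By Lemma 4.1(ii) they have lifts in $W(go,ho)$. For pinned ends we choose the lifts $go$ and $ho$, respectively. After translating by an element of $K$, the first lift is $\tilde a$. By Lemma 4.1(i), the second is then one of the points $\tilde b$ above.

In what follows, $C$ denotes various uniform constants that do not depend on $D$. Let $\beta$ be a $d_X$-geodesic from $go$ to $ho$. By Lemma 4.1(iii), it contains points $a^*,b^*$ within $C$ of $\tilde a,\tilde b$. For pinned ends we take $a^*=\tilde a$ and $b^*=\tilde b$, respectively.

By (10) there is $z\in\beta$ within $R$ of $wo$. Its image is within $C$ of $m$. The projection is $\frac12$-Lipschitz, so
$$d_X(z,\tilde a),\ d_X(z,a^*)\ge2D-C\qquad\text{if }a\text{ is not pinned},\tag{11}$$
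and likewise for $b$.

The image of the subsegment $[a^*,b^*]$ of $\beta$ is a uniform quasi-geodesic with endpoints within $C$ of $a$ and $b$. It therefore passes within $C$ of $m$. Since all of $\beta$ projects to a uniform quasi-geodesic, $z$ is within $C$ of $[a^*,b^*]$. Pinned ends correspond to endpoints of $\beta$, so for large $D$ the estimate (11) forces $z\in[a^*,b^*]$.

Consider the quadrilateral with vertices $\tilde a,a^*,b^*,\tilde b$. Each of its two short sides is a single point if the corresponding end is pinned. Otherwise it is at distance at least $2D-C$ from $z$. By slimness, $z$ is within $8\delta$ of $[\tilde a,\tilde b]$, and hence within $9\delta$ of one of the points $\tilde m$.

The ends of the configuration about $\tilde m$ are at distance at least $D-C$ from the short sides belonging to unpinned ends. For large $D$, slimness puts them within $8\delta$ of $\beta$. An end of this configuration can be pinned only if the corresponding end of $(a,m,b)$ is pinned, by (11). In that case it equals $go$ or $ho$, as required.

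Thus $(g,h)$ follows this configuration, and $wo$ is within $R+9\delta$ of $\tilde m$. So $w$ is counted. All the requirements on $D$ were independent of $j$, which completes the proof. ∎

**Theorem 4.4.** *The group $\Gamma$ of Theorem 3.3 has the rapid decay property.*

*Proof.* Let $f_1,f_2,f_3$ be nonnegative functions on $G_j$, supported in $\{g:|g|_j\le1\}$. Put $F_i(x,y)=f_i(x^{-1}y)$ if $1\in I_j(x,y)$, and $F_i(x,y)=0$ otherwise. By Lemma 4.3(i) and (iii),
$$\sum_{x,y}F_i(x,y)^2=\sum_gf_i(g)^2\,|I_j(1,g)|\le M^{j+1}\|f_i\|_2^2.$$
By Lemma 4.3(ii), every triple $(1,g,gh)$ has a left translate $(x,y,z)$ such that $1$ lies in $I_j(x,y)$, $I_j(y,z)$ and $I_j(x,z)$. The Cauchy–Schwarz inequality then gives
$$\sum_{g,h}f_1(g)f_2(h)f_3(gh)\le\sum_{x,y,z}F_1(x,y)F_2(y,z)F_3(x,z)\le M^{3(j+1)/2}\prod_{i=1}^3\|f_i\|_2.\tag{12}$$

The map $\pi_j$ is injective on $\{g:|g|_j\le1\}$. Otherwise its kernel would contain a nontrivial $k$ with $|k|_j\le2$, and the last nontrivial image of $k$ in the sequence $(G_i)$ would contradict (5).

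Given $r\ge1$, let $j\ge0$ be least with $2^{-j}r\max_{s\in S}|s|_0\le\frac12$. Functions supported in the ball of radius $r$ in $\Gamma$ lift to $\{g:|g|_j\le\frac12\}$. The lifting preserves their $\ell^2$-norms and the $\ell^2$-norm of the convolution of any two of them. Since $2^j=O(r)$, (12) gives constants $C,\alpha$ such that
$$\|f_1*f_2\|_2\le Cr^\alpha\|f_1\|_2\|f_2\|_2$$
for all complex $f_1,f_2$ supported in that ball.

Now let $f$ be self-adjoint and supported in the ball. Apply the last inequality repeatedly to the convolution powers $f^{2^k}$. As the canonical trace is faithful,
$$\|f\|_{C^*_{\rm red}(\Gamma)}=\lim_k\|f^{2^k}\|_2^{2^{-k}}\le\|f\|_2\prod_{k\ge1}\big(C(2^{k-1}r)^\alpha\big)^{2^{-k}}=C(2r)^\alpha\|f\|_2.$$
The general case follows by taking real and imaginary parts. ∎

For the last result we use three known theorems. An *unconditional completion* of a group ring is its completion in an algebra norm for which $|f|\le|f'|$ implies $\|f\|\le\|f'\|$.

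- For a hyperbolic group $H$, the assembly map to the K-theory of any unconditional completion is an isomorphism, by Lafforgue [18] and Mineyev–Yu [19]. For a norm dominated by the $\ell^1$-norm, this map factors through $K_*(\ell^1(H))$.
- For a direct limit $\Gamma$ of hyperbolic groups, with structure maps that need not be injective, the assembly map to $K_*(\ell^1(\Gamma))$ is an isomorphism [4].
- For a countable exact group, the Baum–Connes assembly map is injective [15, 16, 21].

**Corollary 4.5.** *For the group $\Gamma$ of Theorem 3.3, the Baum–Connes assembly map*
$$K^{\rm top}_*(\Gamma)\to K_*(C^*_{\rm red}(\Gamma))$$
*is an isomorphism.*

*Proof.* Injectivity follows from Theorem 3.3. By [4], it remains to show that $K_*(\ell^1(\Gamma))\to K_*(C^*_{\rm red}(\Gamma))$ is onto.

Let $\mathcal A$ be the completion of $\mathbf C\Gamma$ in the norm $\|f\|_{\mathcal A}=\|\,|f|\,\|_{C^*_{\rm red}(\Gamma)}$. By Theorem 4.4, a matrix $f$ over $\mathbf C\Gamma$ satisfies
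$$\|f^k\|_{\mathcal A}\le C_fk^\alpha\|f^k\|_{C^*_{\rm red}(\Gamma)}\qquad(k\ge1).$$
So it has the same spectral radius in both completions.

If $f$ is invertible over $C^*_{\rm red}(\Gamma)$, approximate its inverse by a matrix $f'$ over $\mathbf C\Gamma$. Then $1-ff'$ and $1-f'f$ have spectral radius less than $1$, so $f$ is invertible over $\mathcal A$. Thus matrices over $\mathbf C\Gamma$ have the same spectrum in both completions. Approximation and holomorphic functional calculus now show that $K_*(\mathcal A)\to K_*(C^*_{\rm red}(\Gamma))$ is onto.

Let $\mathcal A_j$ be the completion of $\mathbf CG_j$ in the norm $\|(\pi_j)_*|f|\,\|_{\mathcal A}$. This is an unconditional completion, and its norm is dominated by the $\ell^1$-norm. The maps $\mathcal A_j\to\mathcal A_{j+1}\to\mathcal A$ are contractive.

If $f\in\mathbf CG_j$, then for large $J$ the map $\pi_J$ is injective on the image of the support of $f$. The images of $f$ in $\mathcal A_J$ and in $\mathcal A$ then have the same norm. Hence $\mathcal A$ is the Banach inductive limit of the $\mathcal A_j$, and every class in $K_*(\mathcal A)$ comes from some $K_*(\mathcal A_j)$.

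By [18, 19], such a class comes from $K_*(\ell^1(G_j))$, and therefore from $K_*(\ell^1(\Gamma))$. ∎
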